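\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\def\endpf{\hfill\ensuremath{\square}\par\medskip}
\def\D{\mathbb D}
\def\T{\mathbb T}
\def\N{\mathbb N}
\newcommand{\bx}{\mathrm{box}}
\newcommand{\op}{\mathrm{open}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Sharp Box Condition on the Polydisc]{The Sharp Box Condition for
Carleson Measures on the Polydisc, and the Gap between Rectangular and
Product BMO}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carleson showed in 1974 that testing on rectangles does not characterize
Carleson measures in two parameters. We determine the size of this failure
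in every number $n\ge2$ of parameters. For dyadic rectangles of $N$ shapes,
the largest ratio of the open set constant to the rectangle constant has
order $(\log N)^{\lfloor n/2\rfloor}$. This gives the sharp comparison of
rectangular and product BMO. For nondecreasing $\varphi$, we also prove that
the box condition $\mu(S(R))\le|R|\varphi(|R|)$ forces $\mu$ to be a Carleson
measure for $H^p(\D^n)$, $0<p<\infty$, if and only if
$\varphi(t)=O((\log\log(1/t))^{-\lfloor n/2\rfloor})$. In particular, the
tridisc needs no more than the bidisc. The upper bounds come from comparing
two rectangles in a majority of their sides and iterating a one-parameter
moment inequality in the other variables.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\D$ be the unit disc and $\T$ its boundary, identified with $[0,1)$
through $\theta\mapsto e^{2\pi i\theta}$. We fix $n\ge2$ and put
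\[
\nu=\lfloor n/2\rfloor .
\]
A rectangle in $\T^n$ is a product $R=I_1\times\cdots\times I_n$ of arcs, and
$|R|$ is its normalized Lebesgue measure. The box over $R$ is
\[
S(R)=S(I_1)\times\cdots\times S(I_n),\qquad
S(I)=\{re^{2\pi i\theta}:\theta\in I,\ 1-|I|\le r<1\}.
\]
A positive Borel measure $\mu$ on $\D^n$ satisfies the box condition if
\begin{equation}\label{box}
\mu(S(R))\le C|R|\qquad\text{for every rectangle }R.
\end{equation}
For $0<p<\infty$, it is a Carleson measure for the holomorphic Hardy space
$H^p(\D^n)$ if
\begin{equation}\label{holo}
\int_{\D^n}|F|^p\,d\mu\le C\|F\|_{H^p}^p,\qquad F\in H^p(\D^n).
\end{equation}
We also consider the embedding
\begin{equation}\label{poisson}
\int_{\D^n}|P[f]|^2\,d\mu\le C\|f\|_2^2,\qquad f\in L^2(\T^n),
\end{equation}
where $P[f]$ is the $n$-fold Poisson integral.

These notions have dyadic counterparts. Write $\N=\{0,1,2,\ldots\}$. A dyadic
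rectangle has \emph{shape} $j\in\N^n$ if $|I_i|=2^{-j_i}$ for every $i$. Its
eccentricity is the ratio of its longest side to its shortest side. For a
family $\alpha=(\alpha_R)$ of nonnegative numbers indexed by the dyadic
rectangles, set
\begin{equation}\label{norms}
\|\alpha\|_{\bx}=\sup_Q\frac1{|Q|}\sum_{R\subset Q}\alpha_R,
\qquad
\|\alpha\|_{\op}=\sup_\Omega\frac1{|\Omega|}\sum_{R\subset\Omega}\alpha_R .
\end{equation}
Here $Q$ runs over dyadic rectangles and $\Omega$ over their unions. The
shapes of $\alpha$ are those of the rectangles with $\alpha_R\neq0$. If
$f=\sum_Rf_Rh_R$ is an expansion in the $L^2$-normalized product Haar
functions, then
\[
\|f\|_{\mathrm{rect}}=\big\|(|f_R|^2)\big\|_{\bx}^{1/2},
\qquad
\|f\|_{\mathrm{BMO}}=\big\|(|f_R|^2)\big\|_{\op}^{1/2}
\]
are its dyadic rectangular and product BMO norms.

The notation $A\lesssim B$ means $A\le CB$, where $C$ depends only on $n$ and
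on the exponent $p$ of the statement in question. We use $A\cong B$ for
two-sided bounds. Integrals and norms with no indicated domain are taken over
$\T^n$, and multi-indices are ordered coordinatewise.

In one variable, \eqref{box}, \eqref{holo} and \eqref{poisson} are equivalent
by Carleson's theorem \cite{C1}, and the two quantities in \eqref{norms} are
equal. Carleson \cite{C2} then showed that the box condition is insufficient
on the bidisc. Chang \cite{Ch} proved that \eqref{poisson} is characterized by
testing on all open sets. The open set condition also describes the dual of the
product Hardy space; see Chang--Fefferman \cite{CF} and, for martingales,
Bernard \cite{Be}. R.~Fefferman \cite{F} showed that the John--Nirenberg
inequality fails for rectangular BMO, and Blasco--Pott \cite{BlP} studied the
spaces between the two versions of BMO.

Rectangles are much easier to test than open sets, so it is natural to ask how
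much is lost by testing only on them. Let
\begin{equation}\label{rho}
\rho_n(N)=\sup\left\{\frac{\|\alpha\|_{\op}}{\|\alpha\|_{\bx}}:
\ \alpha\ne0\text{ has at most $N$ shapes}\right\}.
\end{equation}
Carleson's example says that $\rho_2(N)\to\infty$. Counting the shapes in the
form of that example given by Tao \cite{T} yields $\rho_2(N)\gtrsim\log N$.
The trivial upper bound is $N$, and a Rademacher--Menshov splitting in each
variable lowers it to $C(\log N)^{2n}$. To our knowledge, the true order of
$\rho_n(N)$ has not been determined in the literature for any $n\ge2$. Our
first theorem determines it for all $n$.

\begin{Theorem}\label{thm1}
For every integer $N\ge2$,
\[
\rho_n(N)\cong(\log N)^{\lfloor n/2\rfloor}.
\]
The order is the same if the supremum in \eqref{rho} is taken instead over the
families supported on rectangles with all sides at least $2^{-N}$, or on
rectangles of eccentricity at most $2^N$.
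\end{Theorem}

Thus Carleson's example is extremal in two parameters, up to a constant. It is
still extremal in three, since a new logarithm appears only with each new pair
of variables. For functions we obtain the following sharp estimates.

\begin{Corollary}\label{cor:bmo}
Let $N\ge2$ and $2<p<\infty$. If $f=\sum_Rf_Rh_R$ involves at most $N$ shapes,
then
\[
\|f\|_{\mathrm{BMO}}\lesssim(\log N)^{\nu/2}\|f\|_{\mathrm{rect}},
\qquad
\|f\|_p\lesssim(\log N)^{\nu(\frac12-\frac1p)}\|f\|_{\mathrm{rect}}.
\]
Both orders of growth are attained.
\end{Corollary}

Theorem \ref{thm1} and its corollary are proved in Section \ref{sec:thm1}. Of
any two shapes, one is at least as fine as the other in $n-\nu$ coordinates.
In a second moment computation these coordinates can be averaged out at no
cost, and each of the other $\nu$ coordinates costs one logarithm.

We next ask how far \eqref{box} must be strengthened to become sufficient, with
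no restriction on the support of $\mu$. For the Dirichlet space of the disc,
the analogous question was answered in \cite{EKMR} by an integral test. On the
polydisc the answer is a pointwise condition, and the critical rate itself is
admissible.

\begin{Theorem}\label{thm2}
Let $0<p<\infty$, and let $\varphi:(0,1]\to(0,\infty)$ be nondecreasing.
Consider the measures on $\D^n$ that satisfy
\begin{equation}\label{phibox}
\mu(S(R))\le|R|\,\varphi(|R|)\qquad\text{for every rectangle }R.
\end{equation}
The following are equivalent.
\begin{enumerate}
\item[(i)] Every such $\mu$ is a Carleson measure for $H^p(\D^n)$.
\item[(ii)] Every such $\mu$ satisfies \eqref{poisson}.
\item[(iii)] $\varphi(t)=O\big((\log\log(1/t))^{-\lfloor n/2\rfloor}\big)$ as
$t\to0$.
\end{enumerate}
Moreover, if $\mu$ satisfies \eqref{box} with $C=1$, and $F$ is a polynomial of
degree at most $N\ge3$ in each variable, then
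\begin{equation}\label{poly}
\int_{\D^n}|F|^p\,d\mu\lesssim(\log\log N)^{\lfloor n/2\rfloor}\|F\|_{H^p}^p,
\end{equation}
and this order of growth is attained.
\end{Theorem}

The proof is given in Section \ref{sec:thm2}. At the critical rate, Theorem
\ref{thm1} splits $\mu$ into infinitely many pieces with bounded open set
constants, and these bounds cannot be summed. We sum the pieces at an earlier
stage, in a Lebesgue space whose exponent depends on the scale.

Both theorems rest on one moment estimate. For a finitely supported $\alpha$,
put
\begin{equation}\label{gj}
g_j=\sum_{R\text{ of shape }j}\frac{\alpha_R}{|R|}\mathbf 1_R,
\qquad G=\sum_jg_j,\qquad M=\int G=\sum_R\alpha_R .
\end{equation}
Let $E^i_t$ denote averaging in the $i$th variable over the dyadic intervals of
length $2^{-t}$. For $B\subset\{1,\ldots,n\}$ and $b\in\N^B$, write
$j_B=(j_i)_{i\in B}$ and define the partial potential
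\begin{equation}\label{Zb}
Z_b=E_b\Big(\sum_{j:\ j_B\ge b}g_j\Big),\qquad E_b=\prod_{i\in B}E^i_{b_i}.
\end{equation}
When $B=\{1,\ldots,n\}$, the value of $Z_b$ on a dyadic rectangle $Q$ of shape
$b$ is $|Q|^{-1}\sum_{R\subset Q}\alpha_R$. Hence
\begin{equation}\label{full}
0\le Z_b\le\|\alpha\|_{\bx},\qquad b\in\N^n .
\end{equation}
In Sections \ref{sec:one} and \ref{sec:thm3} we remove the averages one at a
time and obtain the following.

\begin{Theorem}\label{thm3}
Let $\|\alpha\|_{\bx}\le1$ and $m\ge0$. Suppose that each coordinate $j_i$
takes at most $2^m$ values on the shapes of $\alpha$. If $a=n-\#B\ge1$, then
\[
\|Z_b\|_q\le4q\,(2q+2m)^{a-1}M^{1/q}
\qquad\text{for all }b\in\N^B\text{ and }2\le q<\infty .
\]
\end{Theorem}

The first factor is $q$ and not $q+m$. This is what gives the endpoint in
Theorem \ref{thm2}.

We close the introduction with some comments on earlier work.

\begin{Remark}
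(i) The usual passage from rectangles to open sets is Journ\'e's lemma
\cite{J}; see \cite{P,CLMP} for its versions in more parameters. It weights each
rectangle by a factor that depends on the open set. For a passage under a
Schatten class assumption, see Bampouras--Perfekt \cite{BaP}.

(ii) Estimating a union of rectangles through moments of their overlap goes
back to C\'ordoba--Fefferman \cite{CoF}. The one-parameter inequality that we
iterate is the Garsia--Neveu lemma \cite{G,Ne}.

(iii) The lower bounds use tensor powers of Carleson's example \cite{C2,T}. We
claim no novelty for that example, and include it in order to count its shapes.
We describe it by tests on an ordered binary tree; a description of this kind
also appears in \cite{Strips}.

(iv) It was recently shown in \cite{Bidisc} that Chang's condition is not
necessary for the holomorphic embedding on the bidisc. Thus \eqref{holo} and
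\eqref{poisson} differ for individual measures. By Theorem \ref{thm2}, they
nevertheless follow from the same conditions of the form \eqref{phibox}.
\end{Remark}

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

We use Theorem \ref{thm3} in this section and the next. Its proof does not
depend on either of them.

All the hypotheses that we impose on $\alpha$ persist when some of the
$\alpha_R$ are replaced by zero. To prove $\|\alpha\|_{\op}\le K$ under such a
hypothesis, it is therefore enough to prove
\begin{equation}\label{energy}
\int G^2\le KM
\end{equation}
for all finitely supported families that satisfy it. Indeed, given $\Omega$,
keep only finitely many rectangles contained in $\Omega$. Then $G$ vanishes
outside $\Omega$, so
\[
M^2\le|\Omega|\int G^2\le K|\Omega|M .
\]
Thus $M\le K|\Omega|$ for every such finite subfamily.

The next lemma reduces \eqref{energy} to partial potentials in which only $\nu$
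variables are left unaveraged. Let $\mathcal J_B$ be the set of all $j_B$,
where $j$ is a shape of $\alpha$.

\begin{Lemma}\label{lem:majority}
Let $\alpha$ be finitely supported, and let $\Lambda,\Theta>0$. Suppose that for
every $B$ with $\#B=n-\nu$ there are exponents $q_b\ge2$, $b\in\mathcal J_B$,
such that
\[
\|Z_b\|_{q_b}\le\Lambda M^{1/q_b},
\qquad
\sum_{b\in\mathcal J_B}2^{-q_b}\le\Theta .
\]
Then
\[
\int G^2\le4\binom n\nu\Lambda(1+2\Lambda\Theta)M .
\]
\end{Lemma}

{\bf Proof:}
For $j,k\in\N^n$, the sets $\{i:k_i\ge j_i\}$ and $\{i:j_i\ge k_i\}$ cover
$\{1,\ldots,n\}$. One of them has at least $n-\nu$ elements. By symmetry and
positivity,
\[
\int G^2\le2\sum_{\#B=n-\nu}\ \sum_{j,k:\ k_B\ge j_B}\int g_jg_k .
\]
Fix $B$, and put $g^b=\sum_{j:\,j_B=b}g_j$. Since $E_bg^b=g^b$ and $E_b$ is
self-adjoint, the inner sum equals
\[
\sum_{b\in\mathcal J_B}\int g^b\sum_{k:\ k_B\ge b}g_k
=\sum_{b\in\mathcal J_B}\int g^bZ_b .
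\]
The identity $E_bg^b=g^b$ also gives $g^b\le Z_b$. We split each integral at the
level $Z_b=2\Lambda$ and obtain
\[
\int g^bZ_b
\le2\Lambda\int g^b+(2\Lambda)^{2-q_b}\int Z_b^{q_b}
\le2\Lambda\int g^b+4\Lambda^22^{-q_b}M .
\]
Now sum over $b$, using $\sum_b\int g^b=M$, and then over $B$.
\endpf

{\bf Proof of the upper bounds:}
Let $\alpha$ be finitely supported, with $\|\alpha\|_{\bx}\le1$.

{\bf Case I:} $\alpha$ has at most $N$ shapes.

Take $m=\log_2N$ and $q_b=q=2m$ for every $b$. By Theorem \ref{thm3} with
$a=\nu$, the hypotheses of Lemma \ref{lem:majority} hold with
\[
\Lambda=4q(3q)^{\nu-1}\cong(\log N)^\nu,
\qquad
\Theta=N2^{-q}=N^{-1}.
\]
Since $\Lambda\Theta\lesssim1$, we get
\begin{equation}\label{caseI}
\int G^2\lesssim(\log N)^\nu M .
\end{equation}

{\bf Case II:} every shape of $\alpha$ satisfies $\max_ij_i-\min_ij_i\le N$.

This is the case of eccentricity at most $2^N$, and it includes the case of
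sides at least $2^{-N}$. For $s\in\N$, let $G_s$ be the sum of the $g_j$ with
$sN\le\min_ij_i<(s+1)N$. All coordinates of the shapes in $G_s$ lie in
$[sN,(s+2)N)$. Hence $G_s$ involves at most $(2N)^n$ shapes. Also, $k\ge j$
whenever $j$ occurs in $G_s$ and $k$ occurs in $G_{s'}$ with $s'\ge s+2$.
Therefore
\[
\int G^2
\le3\sum_s\int G_s^2+2\sum_j\int g_j\sum_{k\ge j}g_k
=3\sum_s\int G_s^2+2\sum_j\int g_jZ_j .
\]
By \eqref{caseI} and \eqref{full}, the right-hand side is at most
$C(\log N)^\nu M$. This proves \eqref{energy} in both cases.
\endpf

The lower bounds come from the following form of Carleson's example.

\begin{Lemma}\label{lem:example}
For every $m\in\N$ there is a family $\alpha$ with $2^{m\nu}$ shapes, all of
whose coordinates are less than $2^m$, such that
\[
\|\alpha\|_{\bx}=1,\qquad\sum_R\alpha_R=1,\qquad
|\Omega|\le\Big(\frac4{m+4}\Big)^\nu,
\quad\text{where }\Omega=\bigcup_{\alpha_R\ne0}R .
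\]
\end{Lemma}

{\bf Proof:}
It suffices to treat $n=2$. For general $n$ we take the tensor product of $\nu$
copies, and if $n$ is odd we let the last side of every rectangle be $\T$.

Put $L=2^m-1$. A block of height $h$, $0\le h\le m$, is a subset of
$\{0,\ldots,L\}$ of the form $\{r2^h,\ldots,(r+1)2^h-1\}$ with $r\in\N$. Every
block $v$ of height less than $m$ is the lower or the upper half of a larger
block. Let $\epsilon_k(x)$ be the $k$th binary digit of $x\in[0,1)$. We attach
to $v$ the following test on $(x,y)\in\T^2$:
\[
\begin{cases}
\epsilon_{\min v}(x)=0,&\text{if $v$ is an upper half},\\
\epsilon_{L-\max v}(y)=0,&\text{if $v$ is a lower half}.
\end{cases}
\]
For a block of height $h$, the index of the tested digit is an odd multiple of
$2^h$. Hence different blocks test different digits. The tests are therefore
independent, and each is passed with probability $1/2$.

For $0\le l\le L$, let $\Omega_l$ be the set of points that pass the tests of all
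$m$ blocks $v\ni l$ of height less than $m$. For these blocks, $\min v\le l$ and
$L-\max v\le L-l$. Thus $\Omega_l$ is a union of dyadic rectangles of shape
$(l,L-l)$. Put $\alpha_R=|R|$ for these rectangles, $0\le l\le L$, and
$\alpha_R=0$ otherwise. Since $|\Omega_l|=2^{-m}$, we have $\sum_R\alpha_R=1$.

Let $Q$ be a dyadic rectangle of shape $(e_1,e_2)$, and put
$Y=\{l:e_1\le l\le L-e_2\}$. Conditionally on $Q$, the tests are still
independent. If $\pi(v)$ is the conditional probability of passing the test of
$v$, then
\[
\frac1{|Q|}\sum_{R\subset Q}\alpha_R
=\sum_{l\in Y}\frac{|\Omega_l\cap Q|}{|Q|}
=\Sigma(\{0,\ldots,L\}),
\]
where, for a block $w$,
\[
\Sigma(w)=\sum_{l\in Y\cap w}\ \prod_{v:\ l\in v\subsetneq w}\pi(v).
\]
We show that $\Sigma(w)\le1$ by induction on the height. This is clear for
height zero. If $w$ has lower half $v^-$ and upper half $v^+$, then
\[
\Sigma(w)=\pi(v^-)\Sigma(v^-)+\pi(v^+)\Sigma(v^+).
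\]
If one half misses $Y$, its term vanishes and the bound follows. If both halves
meet $Y$, then $\min v^+>e_1$ and $L-\max v^->e_2$. Neither tested digit is fixed
on $Q$, so $\pi(v^\pm)=1/2$, and the bound follows again. Hence
$\|\alpha\|_{\bx}\le1$, with equality for $Q=\T^2$.

Finally, let $s_h$ be the probability that a given block $w$ of height $h$
contains an $l$ for which the tests of all $v$ with $l\in v\subsetneq w$ are
passed. Then $|\Omega|=s_m$, $s_0=1$, and independence gives
\[
s_{h+1}=1-\Big(1-\frac{s_h}2\Big)^2=s_h\Big(1-\frac{s_h}4\Big).
\]
Consequently $1/s_{h+1}\ge1/s_h+1/4$, and $s_m\le4/(m+4)$.
\endpf

{\bf Proof of the lower bounds:}
Apply Lemma \ref{lem:example} with $m=\lfloor\nu^{-1}\log_2N\rfloor$. The family
has at most $N$ shapes, all its sides are at least $2^{-N}$, and
\[
\|\alpha\|_{\op}\ge|\Omega|^{-1}\gtrsim(\log N)^\nu .
\]
This completes the proof of Theorem \ref{thm1}.
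\endpf

{\bf Proof of Corollary \ref{cor:bmo}:}
Put $\alpha_R=|f_R|^2$. The first inequality and its sharpness restate Theorem
\ref{thm1}.

For the second, assume $\|\alpha\|_{\bx}=1$, so that $M\le1$. Let $s=p/2$, with
conjugate exponent $s'$. The square function inequality for the product Haar
system gives $\|f\|_p^2\cong\|G\|_s$. Let $u\ge0$, let $u_R$ be its average on
$R$, and let $\mathcal Mu$ be its dyadic strong maximal function. Every $R$ with
$u_R>\lambda$ lies in $\{\mathcal Mu>\lambda\}$. Hence
\[
\sum_R\alpha_Ru_R^{s'}\le\|\alpha\|_{\op}\|\mathcal Mu\|_{s'}^{s'}
\lesssim\|\alpha\|_{\op}\|u\|_{s'}^{s'} .
\]
By H\"older's inequality,
\[
\int Gu=\sum_R\alpha_Ru_R\lesssim M^{1/s}\|\alpha\|_{\op}^{1/s'}\|u\|_{s'} .
\]
Thus $\|G\|_s\lesssim(\log N)^{\nu(1-2/p)}$. For the family used in the lower
bounds, $1=\int G\le|\Omega|^{1/s'}\|G\|_s$, which gives the reverse inequality.
\endpf

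\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

We begin with the dyadic form of the sufficiency. In this section $|j|$ denotes
the largest coordinate of a multi-index $j$.

\begin{Lemma}\label{lem:endpoint}
Suppose that for every $j\in\N^n$ and every dyadic rectangle $Q$ of shape $j$,
\begin{equation}\label{dyadicphi}
\sum_{R\subset Q}\alpha_R\le\frac{|Q|}{(\log_2(2+|j|))^\nu}.
\end{equation}
Then $\|\alpha\|_{\op}\lesssim1$.
\end{Lemma}

{\bf Proof:}
We may assume that $\alpha$ is finitely supported and prove \eqref{energy} with
$K\lesssim1$. Put $m_l=2^l$ and write $\alpha=\sum_{l\ge0}\alpha^{(l)}$. Here
$\alpha^{(0)}$ contains the shapes with $|j|<2$, and for $l\ge1$, $\alpha^{(l)}$
contains those with
\[
2^{m_{l-1}}\le|j|<2^{m_l}.
\]
We first check that
\begin{equation}\label{kappa}
\|\alpha^{(l)}\|_{\bx}\le\kappa_l:=n2^\nu m_l^{-\nu}.
\end{equation}
For $l=0$ this is immediate. Let $l\ge1$, and let $Q$ have shape $e$. For each
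$i$, partition $Q$ by cutting its $i$th side into dyadic intervals of length
$2^{-t_i}$, where $t_i=\max\{e_i,2^{m_{l-1}}\}$. Every rectangle of
$\alpha^{(l)}$ inside $Q$ lies in a member of one of these $n$ partitions. By
\eqref{dyadicphi}, each partition accounts for at most $m_{l-1}^{-\nu}|Q|$. This
proves \eqref{kappa}.

Now fix $B$ with $\#B=n-\nu$. For $b\in\N^B$ we choose
\[
q_b=2n\log_2(2+|b|).
\]
Then $q_b\ge4\nu$ and
\begin{equation}\label{sumq}
\sum_{b\in\N^B}2^{-q_b}=\sum_{b\in\N^B}(2+|b|)^{-2n}\lesssim1 .
\end{equation}
Fix $b$, and write $q=q_b$. We have $Z_b=\sum_lZ_b^{(l)}$, where $Z_b^{(l)}$ is
formed from $\alpha^{(l)}$. This term vanishes unless $|b|<2^{m_l}$, and in that
case $q\le4nm_l$. Apply Theorem \ref{thm3} to $\alpha^{(l)}/\kappa_l$, whose total
mass is at most $M/\kappa_l$. For the nonzero terms it gives
\[
\|Z_b^{(l)}\|_q
\le4q(2q+2m_l)^{\nu-1}\kappa_l^{1-1/q}M^{1/q}
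\lesssim q\,m_l^{-1+\nu/q}M^{1/q}.
\]
The exponent $-1+\nu/q$ lies in $(-1,-3/4]$. Summing a geometric series, we get
\[
\|Z_b\|_q
\lesssim qM^{1/q}\sum_{l:\ m_l\ge q/(4n)}m_l^{-1+\nu/q}
\lesssim q^{\nu/q}M^{1/q}
\lesssim M^{1/q},
\]
with constants that depend only on $n$. In view of \eqref{sumq}, Lemma
\ref{lem:majority} applies with $\Lambda,\Theta\lesssim1$.
\endpf

To pass to the polydisc, define for a dyadic interval $I$ and a dyadic rectangle
$R$
\[
W(I)=\{re^{2\pi i\theta}:\theta\in I,\ 1-|I|\le r<1-|I|/2\},
\qquad W(R)=\prod_{i=1}^nW(I_i).
\]
The sets $W(R)$ partition $\D^n$, and $S(Q)$ is the union of the $W(R)$ with
$R\subset Q$. Thus the family $\alpha^\mu_R=\mu(W(R))$ satisfies
\begin{equation}\label{whitney}
\sum_{R\subset Q}\alpha^\mu_R=\mu(S(Q))
\qquad\text{for every dyadic rectangle }Q .
\end{equation}
The next lemma is the standard half of Chang's theorem \cite{Ch}.

\begin{Lemma}\label{lem:chang}
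The embeddings \eqref{poisson} and \eqref{holo} hold with
$C\lesssim\|\alpha^\mu\|_{\op}$.
\end{Lemma}

{\bf Proof:}
Let $u=P[f]$, and let $u^*(\theta)$ be the supremum of $|u|$ over all $W(R)$ with
$\theta\in R$. If $W(R)$ meets $\{|u|>\lambda\}$, then
$R\subset\{u^*>\lambda\}$. Hence
\[
\mu(\{|u|>\lambda\})\le\|\alpha^\mu\|_{\op}\,|\{u^*>\lambda\}| .
\]
For $z\in W(I)$ and $\theta\in I$, the Poisson kernel at $z$, as a function of
$t\in\T$, is at most $C|I|/(|I|^2+\operatorname{dist}(t,\theta)^2)$. So $u^*$ is
dominated by the composition of the $n$ one-variable Hardy--Littlewood maximal
operators applied to $f$, and $\|u^*\|_2\lesssim\|f\|_2$. This gives
\eqref{poisson}.

For $F\in H^p(\D^n)$ and $0<r<1$, the function $|F(rz)|^{p/2}$ is subharmonic in
each variable. It is therefore at most the Poisson integral of its boundary
values. We apply \eqref{poisson} and let $r\to1$; Fatou's lemma gives
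\eqref{holo}.
\endpf

For the converse we need a holomorphic version of Lemma \ref{lem:example}. Fix a
positive integer $k$ with $kp>1$, and put $t_m=2^{-n2^m}$.

\begin{Lemma}\label{lem:holoexample}
For every integer $m\ge1$ there are a measure $\mu_m$ on $\D^n$ and a nonzero
polynomial $F_m$ of degree at most $k2^{2^m}$ in each variable such that
\begin{equation}\label{mum}
\mu_m(S(R))\le|R|\quad\text{for all }R,
\qquad
\mu_m(S(R))=0\quad\text{if }|R|<t_m,
\end{equation}
and
\begin{equation}\label{Fm}
\int_{\D^n}|F_m|^p\,d\mu_m\gtrsim m^\nu\|F_m\|_{H^p}^p .
\end{equation}
\end{Lemma}

{\bf Proof:}
Take $\alpha$ and $\Omega$ from Lemma \ref{lem:example}, and put $d=2^{2^m}$. All
sides of the rectangles of $\alpha$ are at least $2/d$. For a dyadic interval $I$
with midpoint $c_I$, let $z_I=(1-\frac34|I|)e^{2\pi ic_I}$. Set
\[
\tau=\sum_R\alpha_R\,\delta_{z_R},\qquad z_R=(z_{I_1},\ldots,z_{I_n})\in W(R).
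\]
This is a probability measure, and $\tau(S(Q))\le|Q|$ for dyadic $Q$. Any arc $I$
is covered by at most two dyadic intervals of length between $|I|$ and $2|I|$.
Hence $\tau(S(R))\le4^n|R|$ for every rectangle $R$. A box that meets the support
of $\tau$ has all its sides at least $1/d$. So $4^{-n}\tau$ satisfies
\eqref{mum}.

Let $\phi$ be the convolution of $\mathbf 1_\Omega$ with the product of $n$
Fej\'er kernels $d^{-1}(\sin\pi dt/\sin\pi t)^2$. Each kernel is at least
$4d/\pi^2$ for $|t|\le1/(2d)$. Thus $\phi\ge0$, $\phi\gtrsim1$ on $\Omega$, and
$\|\phi\|_{kp}^{kp}\le|\Omega|$. The Poisson kernel at $z_I$ is at least $c/|I|$
on $I$. It follows that $P[\phi]\gtrsim1$ on the support of $\tau$.

Write $\phi=\sum_{\sigma\in\{+,-\}^n}\phi_\sigma$, where $\phi_\sigma$ contains
the frequencies whose $i$th coordinate is nonnegative for $\sigma_i=+$ and
negative for $\sigma_i=-$. M.~Riesz's theorem, applied in each variable, gives
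\[
\|\phi_\sigma\|_{kp}^{kp}\lesssim|\Omega|\lesssim m^{-\nu}.
\]
On the other hand, for at least one $\sigma$,
\[
\int_{\D^n}|P[\phi_\sigma]|^{kp}\,d\tau\gtrsim1 .
\]
Fix this $\sigma$, and let $z^\sigma$ be obtained from $z$ by conjugating the
coordinates with $\sigma_i=-$. Then $F_m(z)=P[\phi_\sigma](z^\sigma)^k$ is a
holomorphic polynomial of degree at most $kd$ in each variable, and
$\|F_m\|_{H^p}^p=\|\phi_\sigma\|_{kp}^{kp}$. Let $\mu_m$ be the image of
$4^{-n}\tau$ under $z\mapsto z^\sigma$. This map takes boxes to boxes of the same
size, so \eqref{mum} holds. The last two displays give \eqref{Fm}.
\endpf

{\bf Proof of the equivalences:}
Assume (iii). Since $\varphi$ is bounded,
\[
\varphi(t)\le C_\varphi\big(\log_2(2+\log_2(1/t))\big)^{-\nu},\qquad0<t\le1 .
\]
A dyadic rectangle $Q$ of shape $j$ has $\log_2(1/|Q|)\ge|j|$. By \eqref{phibox}
and \eqref{whitney}, the family $\alpha^\mu/C_\varphi$ satisfies
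\eqref{dyadicphi}. Lemmas \ref{lem:endpoint} and \ref{lem:chang} now give (ii).
The last paragraph of the proof of Lemma \ref{lem:chang} shows that (ii) implies
(i).

Suppose that (iii) fails. For $m\ge1$ and $t_{m+1}\le t\le t_m$, monotonicity
gives
\[
\varphi(t)(\log\log(1/t))^\nu\lesssim m^\nu\varphi(t_m).
\]
Hence there are integers $m(s)$, $s\ge1$, with
$m(s)^\nu\varphi(t_{m(s)})\ge4^s$. Put
\[
\mu=\sum_{s\ge1}2^{-s}\varphi(t_{m(s)})\,\mu_{m(s)} .
\]
By \eqref{mum} and monotonicity, each $\varphi(t_m)\mu_m$ satisfies
\eqref{phibox}, and therefore so does $\mu$. But \eqref{Fm} gives
\[
\int_{\D^n}|F_{m(s)}|^p\,d\mu\gtrsim2^s\|F_{m(s)}\|_{H^p}^p
\qquad\text{for every }s .
\]
Thus (i) fails.
\endpf

{\bf Proof of the polynomial estimate:}
Let $r=1-1/N$, let $\widetilde F(z)=F(z/r)$, and let $\widetilde\mu$ be the image
of $\mu$ under $z\mapsto rz$. The integral means of the polynomial
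$(z_1\cdots z_n)^NF(1/z_1,\ldots,1/z_n)$ increase with the radius. Hence
\[
\|\widetilde F\|_{H^p}\le r^{-nN}\|F\|_{H^p}\le4^n\|F\|_{H^p}.
\]
If $z\in\D^n$ and $rz\in S(R)$, then $z\in S(R)$. So
$\|\alpha^{\widetilde\mu}\|_{\bx}\le1$. Every side of a rectangle of
$\alpha^{\widetilde\mu}$ is at least $1/N$, so this family has at most
$(1+\log_2N)^n$ shapes. Theorem \ref{thm1} and Lemma \ref{lem:chang} yield
\[
\int_{\D^n}|F|^p\,d\mu=\int_{\D^n}|\widetilde F|^p\,d\widetilde\mu
\lesssim(\log\log N)^\nu\|F\|_{H^p}^p ,
\]
which is \eqref{poly}. For sharpness when $N\ge4k$, apply Lemma
\ref{lem:holoexample} with the largest $m$ such that $k2^{2^m}\le N$. For smaller
$N$, take $\mu=\delta_0$ and $F=1$. This completes the proof of Theorem
\ref{thm2}.
\endpf

\section{Estimates for one-parameter potentials}\label{sec:one}

Let $(\mathcal F_t)_{t\in\N}$ be a filtration of a probability space, with
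conditional expectations $\mathbb E_t$. Norms in this section are taken on that
space. Let $u_t\ge0$ be bounded and $\mathcal F_t$-measurable, and suppose that
$u_t=0$ for $t$ outside a nonempty finite set $J$. Put
\[
U=\sum_tu_t,\qquad
V_t=\mathbb E_t\Big(\sum_{s\ge t}u_s\Big),\qquad
V^*=\max_{t\in J}V_t .
\]
The first inequality below is the Garsia--Neveu lemma. We include its proof to
show that only the times in $J$ enter the maximum.

\begin{Proposition}[\cite{G,Ne}]\label{prop:garsia}
For $1<q<\infty$ and $\lambda>0$,
\[
\|U\|_q\le q\|V^*\|_q,
\qquad
\mathbb P(V^*>\lambda)\le\lambda^{-1}\,\mathbb EU .
\]
\end{Proposition}

{\bf Proof:}
Let $U_t=\sum_{s\le t}u_s$, $U_{-1}=0$, and $w_t=U_t^{q-1}-U_{t-1}^{q-1}$. Then
$w_t$ is nonnegative and $\mathcal F_t$-measurable, and it vanishes for
$t\notin J$. By convexity,
\[
U^q=\sum_t(U_t^q-U_{t-1}^q)\le q\sum_tU_t^{q-1}u_t
=q\sum_sw_s\sum_{t\ge s}u_t .
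\]
Taking expectations, we find
\[
\mathbb EU^q\le q\sum_{s\in J}\mathbb E(w_sV_s)\le q\,\mathbb E(U^{q-1}V^*).
\]
H\"older's inequality gives the first assertion. The second is Doob's inequality,
since $V_t\le\mathbb E_tU$.
\endpf

In $L^r$ with $r\ge\log_2\#J$, the maximum over $J$ costs only a constant. The
weak type estimate carries the resulting bound down to smaller exponents.

\begin{Proposition}\label{prop:step}
Let $r\ge2$, $K\ge1$ and $M>0$. Suppose that
\[
\#J\le2^r,\qquad\mathbb EU\le M,\qquad
\|V_t\|_r\le KM^{1/r}\quad(t\in J).
\]
Then
\begin{equation}\label{stepr}
\|U\|_r\le2rKM^{1/r},
\end{equation}
and
\begin{equation}\label{stepq}
\|U\|_q\le4qKM^{1/q},\qquad2\le q\le r .
\end{equation}
\end{Proposition}

{\bf Proof:}
We have
\[
\mathbb E(V^*)^r\le\sum_{t\in J}\mathbb EV_t^r\le(2K)^rM ,
\]
so \eqref{stepr} follows from Proposition \ref{prop:garsia}. The weak type
estimate in that proposition gives
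\[
\mathbb E\min\{V^*,2K\}^q
\le qM\int_0^{2K}\lambda^{q-2}\,d\lambda
=\frac q{q-1}(2K)^{q-1}M\le(2K)^qM .
\]
Therefore
\[
\mathbb E(V^*)^q
\le\mathbb E\min\{V^*,2K\}^q+(2K)^{q-r}\,\mathbb E(V^*)^r
\le2(2K)^qM .
\]
Another application of Proposition \ref{prop:garsia} proves \eqref{stepq}.
\endpf

\section{Proof of Theorem \ref{thm3}}\label{sec:thm3}

We may assume $M>0$. We first put the partial potentials \eqref{Zb} in the form
treated in Section \ref{sec:one}.

Let $b\in\N^B$ and $i\notin B$. Let $\mathcal F_t$ be the $\sigma$-algebra on
$\T^n$ generated by the dyadic intervals of length $2^{-t}$ in the $i$th variable
and by all Borel sets in the other variables. Then $\mathbb E_t=E_t^i$. Let $J$ be
the set of values of $j_i$ on the shapes of $\alpha$, and put
\[
u_t=E_b\Big(\sum_{j:\ j_B\ge b,\ j_i=t}g_j\Big).
\]
The operator $E_b$ does not act in the $i$th variable. Hence $u_t$ is
$\mathcal F_t$-measurable. It vanishes for $t\notin J$, and
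\begin{equation}\label{dictionary}
U=Z_b,\qquad V_t=Z_{(b,t)},\qquad\int U\le M,\qquad\#J\le2^m .
\end{equation}
Here $(b,t)\in\N^{B\cup\{i\}}$ extends $b$ by the value $t$ in the $i$th
coordinate.

Fix $q\ge2$ and put $r=q+m$. We claim that
\begin{equation}\label{induction}
\|Z_b\|_r\le(2r)^{a}M^{1/r},\qquad b\in\N^B,\quad a=n-\#B\ge0 .
\end{equation}
If $a=0$, then $0\le Z_b\le1$ by \eqref{full}, and so
$\int Z_b^r\le\int Z_b\le M$. Let $a\ge1$, and assume the claim for $a-1$. Choose
$i\notin B$. By \eqref{dictionary}, the hypotheses of Proposition \ref{prop:step}
hold with $K=(2r)^{a-1}$. Then \eqref{stepr} is \eqref{induction}, and the claim
follows by induction.

With the same choice of $K$, the estimate \eqref{stepq} gives
\[
\|Z_b\|_q\le4q(2r)^{a-1}M^{1/q}=4q\,(2q+2m)^{a-1}M^{1/q}
\]
for every $a\ge1$. This proves Theorem \ref{thm3}.
\endpf

\end{document}
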